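# A Three Dimensional Fermi Liquid at Temperature Zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider spin ½ fermions on $\mathbb Z^3$ with a weak, finite range interaction and a convex Fermi surface that is curved differently at antipodal points. We prove that, in the limit of infinite volume and zero temperature, the momentum distribution jumps across a $C^2$ surface. No counterterm is added to the Hamiltonian. The sector counting that controls two dimensional models is replaced by operator norm bounds on odd Grassmann polynomials.

**Table of Contents**

- §I Introduction
- §II Conventions and Volume Estimates
- §III Scales
- §IV Norms
- §V The Renormalization Group Map
- §VI Operator Bounds
- §VII Overlapping Loops
- §VIII Ladders and the Sunset Graph
- §IX The Fermi Surface
- Appendix A: An Example
- References
- Notation

## I. Introduction

The models of this paper describe spin ½ fermions on $\mathbb Z^3$. Each is specified by

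- a real analytic dispersion relation $e(\mathbf k)$ on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, which includes the chemical potential,
- a real, even, finitely supported pair potential $\mathsf v(\mathbf x)$,
- a real coupling constant $\lambda$.

On the torus $(\mathbb Z/L\mathbb Z)^3$ the Hamiltonian is
$$
\mathsf H=\sum_{\mathbf k,s}e(\mathbf k)\,\mathsf a^*_{\mathbf ks}\mathsf a_{\mathbf ks}
+\frac\lambda2\sum_{\mathbf x,\mathbf y,s,t}\mathsf v(\mathbf x-\mathbf y)\,\mathsf a^*_{\mathbf xs}\mathsf a^*_{\mathbf yt}\mathsf a_{\mathbf yt}\mathsf a_{\mathbf xs}.
$$
Let $\langle\,\cdot\,\rangle_{\beta,L}$ be its Gibbs state. For $k=(k_0,\mathbf k)$ with $k_0\in\frac\pi\beta(2\mathbb Z+1)$, the two point function and the occupation number are
$$
G_{\beta,L}(k)=-\int_0^\beta e^{ik_0\tau}\big\langle e^{\tau\mathsf H}\mathsf a_{\mathbf ks}e^{-\tau\mathsf H}\mathsf a^*_{\mathbf ks}\big\rangle_{\beta,L}\,d\tau ,
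$$
$$
n_{\beta,L}(\mathbf k)=\langle\mathsf a^*_{\mathbf ks}\mathsf a_{\mathbf ks}\rangle_{\beta,L}=\frac12+\frac1\beta\sum_{k_0}\operatorname{Re}G_{\beta,L}(k).\tag{I.1}
$$
For $\lambda=0$ we have $G_{\beta,L}=(ik_0-e)^{-1}$, and at temperature zero $n$ jumps across the Fermi surface $F=\{e=0\}$. Landau's theory asserts that a jump survives the interaction unless an instability intervenes. The following hypothesis suppresses the Cooper instability.

**Hypothesis I.1.**

i) *$\nabla e\neq0$ on $F$, and $F$ is the injective image in $\mathbb T^3$ of a closed convex surface in $\mathbb R^3$ with positive Gauss curvature.*

ii) *At any two points of $F$ with opposite outer normals, the second fundamental forms are different forms on the common tangent plane. Equivalently, no surface $\mathbf q-F$ has second order contact with $F$.*

This is an open condition. Appendix A verifies it for a Hubbard model with complex hopping amplitudes of finite range. In the limits below, momenta allowed at finite $\beta$ and $L$ tend to the given ones.

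**Theorem I.2.** *Assume Hypothesis I.1. There are $\lambda_0>0$ and $K$ such that, for $|\lambda|\le\lambda_0$, there exist real functions $a\in C^1(\mathbb T^3)$ and $Z\in C^0(\mathbb T^3)$ with $\|a-e\|_{C^1}+\|Z-1\|_\infty\le K|\lambda|$ and the following properties.*

i) *$F_\lambda=\{a=0\}$ is a $C^2$ surface within $C^2$ distance $K|\lambda|$ of $F$.*

ii) *For $k_0\ne0$, the limit $G(k)=\lim_{\beta\to\infty}\lim_{L\to\infty}G_{\beta,L}(k)$ exists and is continuous, and*
$$
\Big|\frac1{G(k)}-\big(iZ(\mathbf k)k_0-a(\mathbf k)\big)\Big|\le K|\lambda|\,\big(|k_0|+|a(\mathbf k)|\big)^{3/2}.
$$

iii) *For $\mathbf k\notin F_\lambda$, the limit $n(\mathbf k)=\lim_{\beta\to\infty}\lim_{L\to\infty}n_{\beta,L}(\mathbf k)$ exists, and $n+\frac{\operatorname{sgn}a}{2Z}$ extends continuously to $\mathbb T^3$. Thus $n$ jumps by $1/Z=1+O(\lambda)$ at every point of $F_\lambda$.*

Feldman, Knörrer and Trubowitz proved the existence of such a jump in two dimensions [FKTf, FKTl, FKTo, FKTr]. The use of asymmetry goes back to [FKLT]. Their theorem prescribes the interacting Fermi curve and adds a counterterm that holds it in place. The removal of such counterterms was carried out to all orders of perturbation theory in [FST]. At positive temperature, with $|\lambda|\log\beta$ small, two dimensional models were constructed in [DR] and, without a counterterm, in [BGM].

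The nonperturbative arguments in these papers rest on the sectors of [FMRT]. They use the fact that in two dimensions the momenta at a vertex essentially come in pairs. In three dimensions they do not. The closest published results known to us are the single scale bound of [MR] and the bound of [DMR], for $|\lambda|\log\beta$ small, on the contributions that need no renormalization. Theorem I.2 passes to three dimensions and to temperature zero, and it concerns the given Hamiltonian. We make no claim about symmetric Fermi surfaces, higher Green's functions, or analyticity in $\lambda$.

We take from [FKTf, FKTr, S] the use of Wick ordering and the separation of ladders from overlapping loops, and from [FST] the volume gain due to overlapping loops. We absorb the quadratic term into the covariance at each scale, as in [BGM]. There are three further ingredients.

1. Each branch of a fermionic tree expansion is odd, so its operator norm is controlled by an anticommutator. Tree lines can then be estimated in $L^2$ rather than $L^1$. Grassmann fields were represented by bounded operators in [OS]; see also [ABDG]. Anticommutator bounds for odd operators are used in [Ch], and other Poincaré inequalities for fermions are proved in [BL].
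2. A norm on quartic kernels is strong enough for these operator bounds, yet weak enough that the static contributions of successive scales are summable.
3. A special cutoff makes the leading part of the static particle–hole bubble vanish at each scale. It takes the place of the ladder analysis of [FKTl].

Sections II–IV set up geometry, scales and norms. The induction is formulated in §V. Large orders are controlled in §VI, and the remaining orders in §VII and §VIII. Theorem I.2 is proved in §IX. A table of notation follows the references.

## II. Conventions and Volume Estimates

**Conventions II.1.**

i) Put $\delta=10^{-10}$, $\kappa=10^{-8}$, $\kappa'=10^{-3}$. The scale parameter $M$ is the eighth power of a large integer, depending only on $e$, with $M^\delta\ge2^{10}$. Set
$$
R_j=M^j,\qquad \rho_j=M^{j+1/2},\qquad r_j=M^{j+9/8},\qquad r_j'=M^{j+11/8}.
$$
The letter $K$ denotes constants that depend only on $e$, $\mathsf v$ and $M$, and $x\lesssim y$ means $x\le Ky$. The coupling constant is chosen last, and $\beta$ is large.

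ii) Momentum space is $\mathbb R\times\mathbb T^3$, with normalized Lebesgue measure $dk$. It is dual to $X=\mathbb R\times\mathbb Z^3$. We write $\int d^*k$ for $(\beta L^3)^{-1}$ times the sum over the momenta allowed at finite $\beta$ and $L$, and
$$
\langle U\rangle=\sup_{\mathbf c,\ t\ge\beta^{-2}}\ t^{-2}\int_{|\mathbf k-\mathbf c|\le t}|U(k)|\,d^*k .
$$
At fixed $\beta$, the derivatives of all our integrands are bounded uniformly in $L$. So a sum over a spatial momentum differs from the integral by $o(1)$. We take $L$ so large, depending on $\beta$ and $\lambda$, that these errors are smaller than the bounds being proved, and we do not display them.

iii) For a smooth function $f$ of one or several momenta, possibly operator valued, and for $x\in X$, set
$$
[f]_r(k)=\sum_{n\ge0}\frac{\|\nabla^nf(k)\|}{n!^2\,r^n},\qquad w_r(x)=e^{\sqrt{|x|/r}} .
$$
For several positions, $w_r$ is evaluated at their diameter. The $L^1$ norm of a translation invariant kernel is taken with one argument fixed. We have $[fg]_r\le[f]_r[g]_r$, and $[f]_{r'}\le|f|+\frac r{r'}[f]_r$ for $r'\ge r$.

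We use the standard properties of this Gevrey class. Bounds on $[f]_r$ give decay $1/w_{cr}$ of the Fourier transform. A $w_r$-weighted $L^1$ bound on the Fourier transform bounds $[f]_{cr}$. The class is stable under composition and reciprocals. Each such operation multiplies the radius by a factor $c$ independent of $M$, and the powers of $M^{1/8}$ that separate our radii absorb these factors.

Let $S$ be a surface that is $C^2$ close to $F$, and let $S_\epsilon$ be its $\epsilon$-neighbourhood. A measure $\nu$ on $S_\epsilon$ is *regular* if every ball of radius $t\ge\epsilon$ has mass $\lesssim t^2$. Set
$$
g_\pm(\mathbf q)=\epsilon^{-2}\operatorname{vol}\{\mathbf p\in S_{2\epsilon}:\ \mathbf q\pm\mathbf p\in S_{2\epsilon}\}.
$$
We write $g$ for either function. Covering by balls of radius $\epsilon$ gives, for regular $\nu$,
$$
\nu\{\mathbf p:\ \mathbf q\pm\mathbf p\in S_\epsilon\}\lesssim\epsilon\,g_\pm(\mathbf q).\tag{II.1}
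$$

**Lemma II.2.** *Let $\nu,\nu'$ be regular and $\epsilon\le\frac12$. The following hold uniformly in $S$, in $\mathbf y\in\mathbb T^3$ and in the signs.*

i) *$\epsilon g_-(\mathbf q)\lesssim\epsilon^{1/2}$ and $\epsilon g_+(\mathbf q)\lesssim(1+|\mathbf q|/\epsilon)^{-1/2}$.*

ii) *$\int g(\mathbf y\pm\mathbf p)^2\,d\nu(\mathbf p)\lesssim|\log\epsilon|^6$.*

iii) *Let $\mathbf p''=\mathbf y\pm\mathbf p\pm\mathbf p'$, and let $Y$ be covered by $t\epsilon^{-2}$ balls of radius $\epsilon$. The event that $\mathbf p''\in S_\epsilon$ and one of $\mathbf p,\mathbf p',\mathbf p''$ lies in $Y$ has $\nu\otimes\nu'$ measure $\lesssim t^{1/2}\epsilon|\log\epsilon|^3$. In particular, $\{\mathbf p''\in S_\epsilon\}$ has measure $\lesssim\epsilon|\log\epsilon|^3$.*

**Proof:** i) By Hypothesis I.1.ii, the functions $e(\mathbf q-\cdot)$ on $F$ have nowhere vanishing 2-jets. Since the curvature is positive, so do the functions $e(\mathbf q+\cdot)$ for $\mathbf q\ne0$. The limits $\mathbf n\cdot\nabla e$ of $e(\mathbf q+\cdot)/|\mathbf q|$ as $\mathbf q\to0$ have nowhere vanishing 1-jets on $F$.

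Write $S=\{\tilde e=0\}$ with $\tilde e$ $C^2$ close to $e$. By compactness, these properties hold uniformly for $\tilde e(\mathbf q-\cdot)$ and $\tilde e(\mathbf q+\cdot)/|\mathbf q|$ on $S$. So on each chart of a fixed finite cover, either the function or a first or second directional derivative is bounded away from zero. The set where its modulus is at most $t$ therefore has area $\lesssim t^{1/2}$.

ii) Let $\mu$ be the area measure of $S$. The phase $\mathbf x\cdot\mathbf k$ has two critical points on $S$. Remove caps of radius $|\mathbf x|^{-1/2}$ around them and integrate by parts once. This needs only $C^2$ bounds and gives $|\hat\mu(\mathbf x)|\lesssim\log(2+|\mathbf x|)/(1+|\mathbf x|)$.

Now $g$ is dominated by the convolution of two copies of $\mu$, possibly reflected, with a Fejér kernel of degree $\approx1/\epsilon$. The part $f_r$ of this convolution with $|\mathbf x|\approx r$ has $\|f_r\|_2^2\lesssim r^{-1}|\log\epsilon|^4$. Since $f_r$ is a trigonometric polynomial of degree $O(r)$,
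$$
|f_r|^2\lesssim|f_r|^2*r^3(1+r|\cdot|)^{-10}.
$$
Hence $\int|f_r(\mathbf y\pm\mathbf p)|^2d\nu\lesssim r\|f_r\|_2^2$. Sum over the $O(|\log\epsilon|)$ dyadic values of $r$.

iii) Bound $\nu$ and $\nu'$ by $\epsilon^2$ times the counting measure on $\epsilon$-cubes. The three momenta then play symmetric roles, and we may assume $\mathbf p'\in Y$. Apply (II.1) to $\mathbf p$, and then Cauchy–Schwarz and ii) to $\mathbf p'$. ∎

## III. Scales

Let $J$ be the largest integer with $100R_J\le\beta$. Fix an even function $0\le\chi\le1$ that equals one on $[-1,1]$, is supported in $(-2,2)$, and is of Gevrey order $3/2$. Thus $|\hat\chi(t)|\lesssim e^{-c|t|^{2/3}}$.

**Lemma III.1.** *For $1\le j\le J$ there is a function $E_j(\omega,\xi)$, supported in $3\le|\omega|\le4$, $|\xi|\le4$, with $E_j(-\omega,\xi)=\overline{E_j(\omega,\xi)}$, such that*
$$
\bar D_j(k_0,\xi)=\frac{\chi(R_jk_0)\chi(R_j\xi)}{ik_0-\xi}+R_jE_j(R_jk_0,R_j\xi)
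$$
*obeys*
$$
\sum_{k_0\in\frac\pi\beta(2\mathbb Z+1)}\int d\xi\ \bar D_j(k_0,\xi)\,\bar D_j(k_0,\xi+s)=0\qquad\text{for all }s\in\mathbb R.\tag{III.1}
$$
*The quantity $[E_j]_1$ is bounded by an absolute constant, and $E_j$ converges as $\beta\to\infty$.*

**Proof:** Write $\sum_\omega$ for $R_j/\beta$ times the sum over $\omega=R_jk_0$. Put $d_\omega(\xi)=\chi(\xi)/(i\omega-\xi)$ and
$$
B(s)=\sum_\omega\chi(\omega)^2\int d_\omega(\xi)\,d_\omega(\xi+s)\,d\xi .
$$
Then $B$ is real, even and supported in $[-4,4]$. The Fourier transform of $(i\omega-\xi)^{-1}$ is bounded uniformly in $\omega$ and supported on a half line. So $\hat d_\omega$ is bounded, and it is $O(e^{-c|t|^{2/3}})$ on the other half line. Since $\hat B(t)=\sum_\omega\chi(\omega)^2\hat d_\omega(t)\hat d_\omega(-t)$, we get $\hat B(t)=O(e^{-c|t|^{2/3}})$.

For small $c'$, let $\hat P$ be a large multiple of $e^{-c'|\cdot|^{2/3}}*\hat\chi^2$. Then $P$ is supported in $[-4,4]$, $\hat P\ge2|\hat B|$, and $\hat P$ is comparable to $e^{-c'|t|^{2/3}}$.

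We use the factorization theorem of Boas, Kac and Krein [BoK; Bo, Theorem 7.5.1]: a real, even, continuous, positive definite function supported in $[-4,4]$ equals $\int f(\xi)f(\xi+s)\,d\xi$ for a real $f\in L^2[0,4]$, and $\hat f$ may be taken to be the outer function with the required modulus. Let $f_1,f_2$ be these roots of $P$ and $P+B$, with positive integrals. Their Fourier transforms are $O(e^{-c'|t|^{2/3}/2})$. They converge as $\beta\to\infty$, by dominated convergence in the formula for an outer function.

Set $E_j=\phi_1(\omega)f_1(\xi)+i\phi_2(\omega)f_2(\xi)$. Here $\phi_1$ is even and $\phi_2$ is odd. Both are multiples of fixed real functions of Gevrey order $3/2$ supported in $3\le|\omega|\le4$, normalized by $\sum_\omega\phi_a^2=1$. The cross terms in (III.1) vanish by parity or by disjointness of supports. What remains is $B+P-(P+B)=0$. ∎

The covariances are built from functions $\sigma_0,\sigma_1,\dots$, which will be produced in §V. They obey $\sigma_i(-k_0,\mathbf k)=\overline{\sigma_i(k_0,\mathbf k)}$.

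**Definition III.2.** Set $A_0=ik_0-e(\mathbf k)$, $A_{j+1}=A_j-\sigma_j$, and
$$
a_j(\mathbf k)=-A_j(0,\mathbf k),\qquad Z_j(\mathbf k)=-i\partial_{k_0}A_j(0,\mathbf k),\qquad \xi_j=a_j/Z_j,\qquad F_j=\{a_j=0\}.
$$
The functions $a_j$, $Z_j$ and $\xi_j$ are real. For $j\ge1$, the $j^{\rm th}$ *neighbourhood* and its *core* are
$$
\Omega_j=\{|k_0|,|a_j|<5/R_j\},\qquad \Omega_j^\circ=\{|k_0|,|\xi_{j-1}|\le1/R_j\}.
$$
Both $\Omega_0$ and $\Omega_0^\circ$ are all of momentum space. Put $D_0=1/A_0$ and, for $j<J$,
$$
D'_{j+1}=\frac{\chi(R_{j+1}k_0)\chi(R_{j+1}\xi_j)}{A_j}+\frac{R_{j+1}}{Z_j}E_{j+1}(R_{j+1}k_0,R_{j+1}\xi_j),
$$
$$
C_j=D_j-D'_{j+1},\qquad D_{j+1}=\frac{D'_{j+1}}{1-\sigma_jD'_{j+1}},\qquad \Delta_{j+1}=D_{j+1}-D'_{j+1}.
$$
Finally, $D'_{J+1}=0$ and $C_J=(1-\chi(\beta k_0))D_J$, which equals $D_J$ at all allowed frequencies.

On $\Omega^\circ_{j+1}$ we have $D'_{j+1}=1/A_j$, $D_{j+1}=1/A_{j+1}$ and $C_j=0$.

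For a kernel evaluated at given momenta, let $\#_j$ be the number of its legs whose momenta lie outside $\Omega_j$. The first two induction hypotheses, with a small parameter $\varepsilon$, are
$$
[\sigma_i]_{\rho_{i+1}}\le\varepsilon\,2^{i\#_i}R_i^{-2+\delta},\tag{H1}
$$
$$
|\nabla^2_{\mathbf k}\sigma_i(0,\mathbf k)|\le\varepsilon R_i^{-1/500}\qquad\text{for }(0,\mathbf k)\in\Omega_{i+1}.\tag{H2}
$$

**Lemma III.3.** *Let $1\le j\le J$ and $R=R_j$, and assume* (H1) *and* (H2) *for $i<j$.*

i) *$\|A_j-A_0\|_{C^1}\lesssim\varepsilon$, $|\nabla^2A_j|\lesssim R^{2\delta}$ and $|A_j|\ge\frac12(|k_0|+|a_j|)$. On $\Omega_j$, $|\nabla^2(a_j-e)|\lesssim\varepsilon$. In particular, Lemma II.2 applies to $S=F_j$.*

ii) *$C_j$, $D'_{j+1}$ and $\Delta_j$ are supported in $\Omega_j$, and*
$$
[C_j]_{r_j}\lesssim R,\qquad \langle C_j\rangle+\langle D'_{j+1}\rangle+\langle 1_{\Omega_j}/A_j\rangle\lesssim R^{-1},\qquad \langle\Delta_j\rangle\lesssim\varepsilon^{1/2}jR^{-2+\delta}.
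$$

iii) *For $j<J$, up to errors $O(R^{2\delta})$, $D_j=Z_j^{-1}\bar D_j(k_0,\xi_j)$ and $D'_{j+1}=Z_j^{-1}\bar D_{j+1}(k_0,\xi_j)$.*

iv) *If $\mathbf t$ is a unit vector orthogonal to $\nabla a_j(\mathbf k)$, then $|\partial_{\mathbf t}C_j|\lesssim R^{1+2\delta}$ and $|\partial_{\mathbf t}D'_{j+1}|\lesssim R^{2\delta}/|A_j|$.*

v) *$\big|\int\phi\,\Delta_j\,d^*k\big|\lesssim\varepsilon R^{-2+\delta}\sup_{\Omega_j}\big(|\phi|+R^{-1}|\nabla\phi|\big)$.*

**Proof:** i) Sum (H1) and (H2) over $i<j$, using $4^i\le R_i^\delta$ and $\Omega_j\subset\Omega_{i+1}$. The lower bound follows from $|A_j-(ik_0-a_j)|\lesssim\varepsilon|k_0|$.

ii) On the support of $C_j$, $R_{j+1}|A_j|$ is bounded below by an absolute constant. In the variable $R_{j+1}k$, the derivatives of $R_{j+1}A_i$, $R_{j+1}\xi_i$ and $Z_i$, for $i\in\{j-1,j\}$, obey Gevrey bounds there that are independent of $M$. This gives the first estimate. The second follows by using $a_j$ as a coordinate.

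Off the core, $|\Delta_j|\lesssim R^2|\sigma_{j-1}|$. On the core, $\Delta_j=\frac1{A_j}-\frac1{A_{j-1}}=\frac{\sigma_{j-1}}{A_jA_{j-1}}$. Use the first expression for $|k_0|\le\varepsilon R^{-2}$ and the second otherwise. Each contributes $\lesssim\varepsilon R^{-2+\delta}\log(R/\varepsilon)$.

iii) Use $A_j=Z_j(ik_0-\xi_j)+O(R^{2\delta}k_0^2)$. On $\Omega_j$, we also have $A_j-A_{j-1}=O(R^{-2+\delta})$, $\xi_j-\xi_{j-1}=O(R^{-2+\delta})$ and $Z_j-Z_{j-1}=O(R^{-1+\delta})$.

iv) On $\Omega_j$, for $i\in\{j-1,j\}$, we have $|\partial_{\mathbf t}A_i|+|\partial_{\mathbf t}\xi_i|\lesssim R^{-1+2\delta}$ and $|\partial_{\mathbf t}Z_i|\lesssim R^{2\delta}$. Also $|\partial_{\mathbf t}A_j|\lesssim R^{2\delta}|k_0|$. Apply the chain rule.

v) By the bound off the core, we may insert the cutoff $\chi(2Rk_0)\chi(2R\xi_{j-1})$. With $A^t=A_{j-1}-t\sigma_{j-1}$ and $\mathbf u=\nabla e$, we then have
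$$
\Delta_j=\int_0^1\frac{\sigma_{j-1}}{(A^t)^2}\,dt=-\int_0^1\frac{\sigma_{j-1}}{\partial_{\mathbf u}A^t}\,\partial_{\mathbf u}\frac1{A^t}\,dt .
$$
Integrate by parts in $\mathbf k$ and use $\int_{\Omega_j}|A^t|^{-1}d^*k\lesssim R^{-1}$. ∎

## IV. Norms

Let $r\in\{r_1,\dots,r_J\}$. Let $w$ be either $1$ or $w_\rho$, where $\rho$ exceeds every radius $r$ in use by a factor of at least $M^{1/8}$. For a Hilbert space valued function $f$ on $X$, set
$$
|||f|||_r=r\sum_\square\ \sup_\square w\ \|1_\square f\|_2 ,
$$
where the sum runs over a grid of cubes of side $r$. The factor $r$ is the one in the Agmon–Hörmander trace estimate [AH] for codimension two. Functions of momentum act on $f$ as Fourier multipliers.

**Lemma IV.1.**

i) *If $[m]_r\le1$, with $m$ possibly operator valued, then $|||mf|||_r\lesssim|||f|||_r$.*

ii) *$\int\|\hat f\|^2|U|\,d^*k\lesssim\langle U\rangle\,|||f|||_r^2$.*

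iii) *$|||C_if|||_{\max(r,r_i)}\lesssim R_i|||f|||_r$ and $|||(mC_i)^\vee|||_{r_i}\lesssim R_i^2\,\big\|[m]_{r_i}\big\|_{L^2(\Omega_i)}$.*

iv) *$\int w\|f\|\,dx\lesssim r\,|||f|||_r$.*

**Proof:** Since $w$ is submultiplicative, we may assume that $f$ is supported in the cube at the origin.

i) By Plancherel and Leibniz, $\|x^\alpha mf\|_2\le|\alpha|!^2(cr)^{|\alpha|}\|f\|_2$. So the $L^2$ norm of $mf$ on a cube at distance $nr$ is $\lesssim e^{-\sqrt{n/c'}}\|f\|_2$. This is summable against $w$.

ii) We have $\|\hat f\|^2\lesssim\|\hat f\|^2*r^4(1+r|\cdot|)^{-10}$. The integral of any translate of the last kernel against $|U|\,d^*k$ is $\lesssim r^2\langle U\rangle$.

iii) For $r\ge r_i$ use i). For $r<r_i$, the argument of ii) gives
$$
\|\partial^\alpha\hat f\|_{L^2(\Omega_i)}\lesssim R_i^{-1}r^{1+|\alpha|}\|f\|_2 .
$$
Hence $\|x^\alpha C_if\|_2\lesssim|\alpha|!^2(cr_i)^{|\alpha|}\,r\|f\|_2$, and we conclude as in i). The second bound follows from Plancherel in the same way.

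iv) This is Cauchy–Schwarz on a cube of volume $r^4$. ∎

A quartic kernel has legs $\bar\psi(k_1)\psi(k_2)\bar\psi(k_3)\psi(k_4)$ with $k_1+k_3=k_2+k_4$. Its *transfers* are the particle–hole transfers $q=k_1-k_2$ and $q'=k_1-k_4$, and the particle–particle transfer $k_1+k_3$. Spin indices are suppressed, and norms are maximized over them.

**Definition IV.2.**

i) A *multiplier* of level $j$ and height at most $H$, where $1\le H\le R_j$, is a function $m(k)$ together with an envelope
$$
\omega(\mathbf k)=t\,1\{|\mathbf k-\mathbf c|\le10/t\},\qquad 1\le t\le H,
$$
such that $[m]_{\rho_j}\le\omega$. Observe that $\int\omega^2|U|\,d^*k\lesssim\langle U\rangle$ and $\int_{\Omega_i}\omega^2dk\lesssim R_i^{-2}$.

ii) A *packet* of level $j$ and height $H$ is a kernel
$$
\Gamma(k_1,\dots,k_4)=\int d\nu\ \prod_{a=1}^4e^{i(-1)^ak_a\cdot x_a}\,m_a(k_a).
$$
Here $\nu$ is a positive measure. The points $x_a\in X$ and the multipliers $m_a$, of height at most $H$, depend on the integration variable. With $w=w_{\rho_j}(x_1,\dots,x_4)$, the *size* of the packet is
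$$
\mathsf s(\Gamma)=\max\Big\{\int w\,d\nu,\ \ \sup_{a,\mathbf k}\int w\,\omega_a(\mathbf k)^2\,d\nu\Big\}.
$$

iii) For any quartic kernel, set
$$
\|\Gamma\|_j=\inf\sum_t\Big(H_t^{\kappa}\,\mathsf s(\Gamma_t)+H_t^{\kappa'}\sup_{\Omega_j^4}[\Gamma_t]_{\rho_j}\Big).
$$
The infimum is over all representations $\Gamma=\sum_t\Gamma_t$ on $\Omega_j^4$ by packets of level $j$ and heights $H_t$.

**Lemma IV.3.** *Let $\Gamma$ be a packet of level $i$, and let $r\ge r_i$. Attach to two of its legs operator valued functions $\Phi$ that obey $\|(m\Phi)(x)\|\le1$ for all $x$ and all multipliers $m$ of level $i$. The resulting map between the two other legs has norm $\lesssim\mathsf s(\Gamma)$ with respect to $|||\cdot|||_r$.*

**Proof:** Call the two other legs 1 and 2. Split $\nu$ into pieces $\nu_\square$ according to the cube $\square$ that contains $x_2-x_1$. Regard $m_1$ as a symbol with values in $L^2(\nu_\square)$, and $m_2$ as a symbol with values in its dual. Each has
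$$
[m_a]_r^2\lesssim\mathsf s(\Gamma)\big/\inf_\square w_{\rho_i}.
$$
Between the two act a pointwise bounded operator and a translation by a vector in $\square$. Apply Lemma IV.1.i twice. The sum over $\square$ of $\sup_\square w/\inf_\square w_{\rho_i}$ is bounded. ∎

A *ladder* of scale $j$ is a chain of $n\ge2$ quartic kernels, called rungs, in which consecutive rungs are joined by two lines. One line is $C_j$. The other is $U\in\{C_j,D'_{j+1}\}$, and its momentum is integrated with $d^*p$. We write $\Gamma^0$ for the kernel $\Gamma$ with all frequencies set to zero.

**Lemma IV.4.**

i) *For $h\ge j$, $\|\Gamma\|_h\le\|\Gamma\|_j$ and $\|\Gamma-\Gamma^0\|_h\lesssim\frac{R_j}{R_h}\|\Gamma\|_j$.*

ii) *$\|f(k_a)\Gamma\|_j\le\sup[f]_{\rho_j}\,\|\Gamma\|_j$.*

iii) *A ladder of scale $j$ with rungs $\Gamma_1,\dots,\Gamma_n$ has $\|\cdot\|_{j+1}$ norm at most $K^n\prod\|\Gamma_i\|_j$.*

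**Proof:** i) The first claim is clear, and for the second we may assume $h>j$. In each packet take $x_1=0$, and set the frequencies to zero one leg at a time. Let $\tau_a$ be the time component of $x_a$. If $|\tau_a|\le R_h$, then
$$
\chi(R_hk_0/5)\big(e^{\pm ik_0\tau_a}m_a(k)-m_a(0,\mathbf k)\big)
$$
is $O\big((\rho_j+|\tau_a|)/R_h\big)$ times a multiplier of level $h$ with envelope $\omega_a$. If $|\tau_a|>R_h$, keep the two terms separate. In both cases, use
$$
(\rho_j+|\tau_a|)\,w_{\rho_h}\lesssim R_j\,w_{\rho_j}.
$$
The supremum term is handled by the mean value theorem and Convention II.1.iii.

ii) This is immediate from the definition.

iii) Take the rungs to be packets, and fix their integration variables. Let $\omega,\omega'$ be the envelopes at the two ends of the line $C_j$ of a bubble, and $\tilde\omega,\tilde\omega'$ those of its line $U$. In position space the bubble is a product of two functions. Apply Cauchy–Schwarz on each cube. Use Lemma IV.1.iii for the first function and the dual of Lemma IV.1.ii for the second. The weighted $L^1$ norm of the bubble is at most a constant times
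$$
\Big(R_j^2\int_{\Omega_j}\omega^2\omega'^2\,dk\Big)^{1/2}\Big(R_j\int\tilde\omega^2\tilde\omega'^2|U|\,d^*k\Big)^{1/2}.\tag{IV.1}
$$
By Cauchy–Schwarz, the weighted integral of (IV.1) over the variable of either adjacent rung is $\lesssim$ the size of that rung, uniformly in the variable of the other. Integrating along the ladder from either end, we obtain a packet of size at most $K^n\prod\mathsf s(\Gamma_i)$. Its height is the larger of the heights of the end rungs. The supremum term follows from $\sup[C_j]_{r_j}\int|U|\,d^*k\lesssim1$. ∎

Let $\Omega'\subset\Omega_j$ be the neighbourhood of $\Omega_{j+1}$ of width $100/R_{j+1}$. For $H\le R_{j+1}$, let $\{\chi_s\}$ be a Gevrey partition of unity on $\mathbb T^3$, subordinate to cubes $s$ of side $2/H$. A *cell* is a quadruple $\mathbf s$ of cubes that contains the spatial part of a conserved quadruple in $\Omega'^4$. For numbers $y_{\mathbf s}\ge0$, put
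$$
\mathcal M_H(y)=H^{-2}\max_a\ \sup_s\sum_{\mathbf s:\ s_a=s}y_{\mathbf s}.
$$
For a function $f\ge0$, let $\mathcal M(f)$ be $\mathcal M_{R_{j+1}}$ of its suprema over the cells, taken within $\Omega'^4$. Since $H^{-2}$ times the counting measure on cubes is regular, Lemma II.2 gives, with $R=R_j$ and $\epsilon\approx1/R$,
$$
\mathcal M_H(1)\lesssim H^{1+\delta},\qquad \mathcal M\big(g(\mathbf q)\big)\lesssim R^{1+\delta},\qquad \mathcal M\big(1\{|\mathbf q|\le t\}\big)\lesssim t\,R^{1+\delta}.\tag{IV.2}
$$
Here $\mathbf q$ is any of the three transfers and $t\ge1/R$.

**Lemma IV.5.**

i) *If the $\Gamma_{\mathbf s}$ are packets of level $j+1$, height one and size at most $y_{\mathbf s}$, then $\sum_{\mathbf s}\Gamma_{\mathbf s}\prod_a\chi_{s_a}$ is a packet of height $H$ and size $\lesssim\mathcal M_H(y)$.*

ii) *With $[\Gamma]=[\Gamma]_{r_j'}$ and suprema over $\Omega'^4$,*
$$
\|\Gamma\|_{j+1}\lesssim R_j^\kappa\sqrt{\mathcal M(|\Gamma|)\,\mathcal M([\Gamma])}+R_j^{\kappa'}\sqrt{\sup|\Gamma|\ \sup[\Gamma]}.
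$$

**Proof:** i) Use the multipliers $\mathrm{const}\,H\chi_s$, and give the cell $\mathbf s$ the mass $\mathrm{const}\,H^{-4}y_{\mathbf s}$. The bound on $\int w\,\omega_a^2\,d\nu$ is then the definition of $\mathcal M_H$. The bound on $\int w\,d\nu$ follows because $O(H^2)$ cubes meet $\Omega'$.

ii) Take $H=R_{j+1}$. Cut $\Gamma$ off smoothly, in frequency as well, to a neighbourhood of a cell that meets $\Omega_{j+1}^4$. Its Fourier transform is bounded in terms of $\sup|\Gamma|$. It is also bounded, with decay $1/w_{cr_j'}$, in terms of $\sup[\Gamma]$. Taking the geometric mean, its weighted $L^1$ norm is $\lesssim(\sup|\Gamma|\sup[\Gamma])^{1/2}$, with suprema over that neighbourhood. Apply i) and Cauchy–Schwarz. ∎

## V. The Renormalization Group Map

Our Grassmann polynomials are translation invariant, conserve particle number and are $SU(2)$ invariant. Their kernels are functions of arbitrary conserved momenta, although only the values at allowed momenta enter the polynomial. Quadratic kernels are normalized so that multiplying $d\mu_D$ by the exponential of the quadratic form $\sigma$ gives a multiple of $d\mu_{D/(1-\sigma D)}$.

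Let $V_0$ be the quartic polynomial that represents minus the time integral of the interaction. Given $V_j$, define $\tilde W$ by
$$
\log\int e^{V_j(\psi+\zeta)}\,d\mu_{C_j}(\zeta)=\mathrm{const}+{:}\tilde W{:}_{D'_{j+1}} .
$$
Let $\sigma_j$ be the quadratic kernel of $\tilde W$, let $W^{(j+1)}$ be its part of degree at least four, and put $V_{j+1}={:}W^{(j+1)}{:}_{D'_{j+1}}$. The quadratic term is absorbed into the measure, which turns $D'_{j+1}$ into $D_{j+1}$. For every kernel and covariance, reversing all frequencies is the same as complex conjugation.

We use the tree formula of [BK, AR]. Let $\partial_U^{ab}$ contract one leg of factor $a$ with one leg of factor $b$ by a line $U$, and let $\partial_U^a$ contract two legs of factor $a$. For $j\ge1$, since $C_j+D'_{j+1}-D_j'=\Delta_j$, the formula reads
$$
\tilde W=\sum_{n\ge1}\frac1{n!}\sum_T\int ds\prod_{ab\in T}\partial^{ab}_{C_j}\ \exp\Big(\sum_{a<b}\big(s_{ab}\partial^{ab}_{C_j}+\partial^{ab}_{D'_{j+1}}\big)+\sum_a\partial^a_{\Delta_j}\Big)\prod_{a=1}^nW^{(j)}(\psi_a)\Big|_{\psi_a=\psi}\tag{V.1}
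$$
up to a constant. Here $T$ runs over the trees on $\{1,\dots,n\}$, and $s\in[0,1]^T$. The number $s_{ab}$ is the minimum of $s$ along the path from $a$ to $b$. With $s_{aa}=1$, the matrix $(s_{ab})$ is positive semidefinite.

Lines produced by the exponential are called *loops*. We integrate each loop momentum with $d^*k$, and determine the momenta of tree lines by conservation. This defines the kernels at arbitrary external momenta. In position space, vertices are integrated over $X$, tree lines are inverse Fourier transforms with respect to $dk$, and a loop is $U(x)=\int e^{ik\cdot x}U(k)\,d^*k$.

**Proposition V.1 (The first scale).** *For $j=0$ and small $\lambda$, the kernel of degree $m$ of $\tilde W$ has $L^1$ norm at most $(K|\lambda|)^{\max(1,m/2-1)}$ with respect to the weight $w_{M^{5/4}}$.*

**Proof:** This is the standard ultraviolet step; compare [FKTo, Part 2] and [BGM, §2]. By [PS],
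$$
\big|\det\big(\langle u_a,u_b'\rangle D_0(x_a-y_b)\big)_{a,b\le n}\big|\le\mathrm{const}^n
$$
for all unit vectors $u_a,u_b'$, uniformly in $\beta$ and $L$. Gram's inequality gives such a bound for $D_1'$, and the Laplace expansion then gives one for $C_0=D_0-D_1'$.

The function $C_0-(ik_0-1)^{-1}$ is Gevrey and decays like $k_0^{-2}$ together with its derivatives. So $C_0$ has finite weighted $L^1$ norm. In the tree formula, estimate tree lines in this norm and loops by the determinant bounds. A term with $m$ legs has at least $m/2-1$ vertices. ∎

Put $\theta_j(\mathbf q)=(1+R_j|\mathbf q|)^{-1/2}$. The remaining induction hypotheses concern the quartic kernel $W_4^{(j)}$:
$$
\|W_4^{(j)}\|_j\le\varepsilon,\tag{H3}
$$
$$
[W_4^{(j)}]_{\rho_j}\le\varepsilon\,2^{j\#_j}\quad\text{at all momenta},\tag{H4}
$$
$$
|\partial_uW_4^{(j)}|\le\varepsilon R_j\big(\theta_j(\mathbf q)+\theta_j(\mathbf q')\big)\quad\text{on }\Omega_j^4,\ \text{for unit vectors }u.\tag{H5}
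$$
In (H5), the term $\theta_j(\mathbf q)$ is omitted if $q$ is constant along $u$, and likewise for $q'$.

**Theorem V.2.** *There is a constant $K_1$ such that, if $\varepsilon=K_1|\lambda|$ is small enough, then* (H1) *holds for $i\le J$,* (H2) *for $i<J$, and* (H3)–(H5) *for $1\le j\le J$.*

By Proposition V.1, we may choose $K_1$ so that the bounds for $\sigma_0$ and $W_4^{(1)}$ hold with $\varepsilon/2$. The proof is completed in §IX. Until then we fix $j\le J$ and assume the bounds for $\sigma_0,\dots,\sigma_{j-1}$ and $W_4^{(1)},\dots,W_4^{(j)}$.

Iterate (V.1), expanding all kernels of degree at least six but never a quartic one. Sort the terms according to the role of each leg. This writes $\tilde W$ as a sum, which includes the integrals over $s$, of the following objects.

**Definition V.3.** A *diagram* of step $j$ is a tree with these data.

- Each vertex $v$ has a *birth scale* $i_v\le j$. It carries $W_4^{(i_v)}$ or, if $i_v=1$, possibly a higher kernel of $W^{(1)}$.
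- Each leg is external, half of a tree line, or a loop leg. It has a *scale* between $i_v$ and $j$. External legs have scale $j$.
- A tree line of scale $i$ carries $C_i$.
- The loop legs are divided into *groups*. A group of scale $i$ carries $U\in\{C_i,D'_{i+1},\Delta_i\}$ and contributes $\det\big(\langle u_f,u_{f'}\rangle U(x_f-x_{f'})\big)$, with $\|u_f\|\le2$ and $|\langle u_f,u_{f'}\rangle|\le1$. Its legs are connected to each other by tree lines of scale at most $i$.

The Gram matrices come from $s_{ab}-\delta_{ab}$, $1-\delta_{ab}$ and $\delta_{ab}$ respectively, together with spin. In particular, only a $\Delta$ loop can join two legs of the same vertex.

Let $N$ be the total number of legs. The *age* $\mathfrak a_v$ of a vertex is the sum over its legs of the scale minus $i_v$, and $\mathfrak a=\sum_v\mathfrak a_v$. The *weight* is
$$
\mathrm{wt}=\prod_v\varepsilon_v\prod_{\text{tree lines }\ell}R_\ell\prod_{\text{loop legs }f}R_f^{-1/2}.
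$$
Here $R_\ell$ and $R_f$ are $R$ at the scale of $\ell$ and $f$. The factor $\varepsilon_v$ is $\varepsilon$ for a quartic vertex, and the weighted $L^1$ norm otherwise.

**Proposition V.4.** *Fix $K_0$ and let $\varepsilon$ be small. Sum, with the absolute values of their coefficients, over all diagrams of step $j$ other than those consisting of one quartic vertex. If $m$ denotes the number of external legs, then*
$$
\sum R_j^{2-m/2}\,K_0^N\,M^{\mathfrak a/12}\,\mathrm{wt}\ \le\ K(K_0)\,\varepsilon^2 .
$$

**Proof:** For $m\ge4$, let $u_m$ be the corresponding sum for the diagrams of $W^{(j)}_m$, with their external legs assigned scale $j$. Put $u(t)=\sum u_mt^m$ and $x_j=\sum_{m\ge6}5^mu_m$. Then $u_4\lesssim K_0^4\varepsilon$.

The normalized weight $R_j^{2-m/2}\mathrm{wt}$ is multiplicative under (V.1). A leg that is not used by $T$ has four possible roles. Moreover, $u^{(d)}(4)\le d!\,u(5)$, and $\sum_T\prod_ad_a!\le n!\,8^n$, where the $d_a$ are the degrees in $T$. So the sum in the Proposition is at most $x_j+128\,u(5)^2$, provided $u(5)\le\frac1{16}$.

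Passing from $j$ to $j+1$ multiplies the contribution of a diagram with $m\ge6$ by $M^{2-m/2+m/12}\le M^{-m/12}\le10^{-m}$. Hence
$$
x_{j+1}\le\tfrac12\big(x_j+128\,u(5)^2\big).
$$
Since $x_1=O(\varepsilon^2)$, it follows that $x_j=O(\varepsilon^2)$ uniformly in $j$. ∎

## VI. Operator Bounds

The *clusters of level $h$* of a diagram are the components formed by the vertices born at scale $\le h$ and the tree lines of scale $\le h$. Every group of scale $\le h$ lies within one cluster. Let $m(h)$ be the total number of legs of scale $>h$ on these clusters. Then $\sum_hm(h)=\mathfrak a$.

In this section $w=w_{M^{1/8}r_j}$. A *local vertex* is a kernel of any even degree with finite $w$-weighted $L^1$ norm. That norm is its factor $\varepsilon_v$ in the weight. To estimate a diagram at given external momenta, we multiply each external leg by a frequency cutoff of unit width around its value. These cutoffs are understood below.

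**Theorem VI.1.** *The value of a diagram of step $j$ with $m\ge2$ external legs obeys*
$$
[\mathrm{Val}]_{r_j'}\le R_j^{30m}\,K^N M^{\mathfrak a/50}\,\mathrm{wt}.
$$
*If $j$ is large, there is also a level $\sqrt j\le h\le K\sqrt j$ such that replacing the clusters of level $h$ by their values, regarded as local vertices, gives a diagram of weight at most $R_h^{-m(h)}K^NM^{\mathfrak a/50}\,\mathrm{wt}$.*

For a finite dimensional Hilbert space $\mathcal H$, let $\bigwedge\mathcal H$ act on itself by left multiplication, and let $\|A\|$ be the operator norm. In $\bigwedge(\mathcal H\oplus\mathcal H)$, call the two sets of generators $\psi$ and $\zeta$. If $A$ is homogeneous of degree $n$, then $\|A(\psi+\zeta)\|=2^{n/2}\|A\|$.

**Lemma VI.2.** *If $A\in\bigwedge\mathcal H$ is odd and the vector $\Xi$ contains no $\zeta$, then*
$$
\|A(\psi)\,\Xi\|\le\big\|\big(A(\psi+\zeta)-A(\psi)\big)\Xi\big\|.
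$$

**Proof:** Write $A_\pm=A(\psi\pm\zeta)=A+\eta_\pm$. The generators $\psi+\zeta$ and $\psi-\zeta$ are orthogonal and $A$ is odd, so $A_+$ anticommutes with $A_-^*$. Also $A_\pm^*\Xi=A^*\Xi$, and $\eta_\pm\Xi$ is orthogonal to $A\Xi$. Therefore
$$
0=\langle A_-\Xi,A_+\Xi\rangle+\langle A_+^*\Xi,A_-^*\Xi\rangle=\|A\Xi\|^2+\langle\eta_-\Xi,\eta_+\Xi\rangle+\|A^*\Xi\|^2 .
$$
Finally, $\|\eta_-\Xi\|=\|\eta_+\Xi\|$ by the symmetry $\zeta\to-\zeta$. ∎

Given a diagram, let $\mathcal H_0$ be the direct sum, over its groups, of $L^2(|U|\,d^*k)$ tensored with the span of the $u_f$. Let $\mathcal H=\mathcal H_0\oplus\mathcal H_0^*$, with its canonical skew form $\mathsf b$. Represent a loop leg $f$ at $x$ by
$$
\psi_f(x)=e^{\pm ik\cdot x}\otimes u_f ,
$$
placed in $\mathcal H_0$ or $\mathcal H_0^*$ according to its charge. For one of the two charges, include the phase of $U$. Up to sign, the product of the determinants is the Gaussian expectation $\mathbb E\prod\psi_f(x_f)$ with covariance $\mathsf b$.

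The operators $2^{-1/2}(\phi\wedge\,\cdot\,+\iota_{\mathsf b(\phi,\cdot)})$, where $\iota$ is interior multiplication, obey the anticommutation relations of creation operators. So there is a unit vector $\Xi_0$ such that
$$
\mathbb EA=2^{n/2}\langle\Xi_0,A\,\Xi_0\rangle\qquad\text{for all $A$ of degree }n.\tag{VI.1}
$$

A *branch* $T$ is either a loop leg, or a tree line together with everything on one side of it, provided that side has no external leg. Its loop legs are its *leaves*. Their number $N_T$ is odd, because every vertex has even degree. Integrating over all its vertices gives an odd element $\Phi_T(x)\in\bigwedge\mathcal H$, where $x$ is the position of the root.

All four momenta at a quartic vertex $v$ of a branch lie in $\Omega_{i_v}$. So we may replace the vertex by a packet of height $H_v$, with $\varepsilon_v$ equal to its size, and sum over packets afterwards. Set
$$
b(T)=\mathrm{wt}(T)^{-1}\sup_{m,x}\|(m\Phi_T)(x)\|,
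$$
where $m$ runs over the multipliers whose level is the scale of the root.

Fix an integer $Q\ge e^{3300}$.

**Proposition VI.3.** *Let $h\le j$ be large. Let $T$ be a branch whose vertices are packets or local vertices, and whose scales lie in $[h/Q^2,h]$. Put $S_v=H_v^\kappa M^{\mathfrak a_v/100}$ for a packet, $S_v=M^{h/Q^2}$ for a local vertex, and $S(T)=\prod_vS_v$. Then*
$$
b(T)\le K^{N_T}S(T).
$$

**Proof:** We divide all quantities by their weights, and write $N=N_T$. For a single leaf, $b\lesssim1$ because $\int\omega^2|U|\,d^*k\lesssim\langle U\rangle$.

Otherwise, let $f$ be a leaf. The path from the root to $f$ has $|f|$ edges, and a family of *side branches* hangs from it. Write
$$
(m\Phi_T)(0)=\pm\int\psi_f(y)\,\Theta_f(y)\,dy .
$$
Apply $\Theta_f$ to a unit vector $\Xi$, proceeding outwards from the root. Lemma IV.1.iii bounds each line. Lemma IV.3 bounds each packet, and the corresponding bound for a local vertex is trivial. For some $r\le r_h$,
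$$
|||\Theta_f\Xi|||_r\le\Pi_f:=K^{|f|}\prod_{\text{side branches }T'}b(T').\tag{VI.2}
$$
By Lemma IV.1.iv, for every leaf $f$,
$$
b(T)\lesssim r_h\,\Pi_f .\tag{VI.3}
$$

For a second estimate, order the children of each vertex. This orders the leaves. Let $N_f$ be the rank of $f$. Expand $\eta_T=\Phi_T(\psi+\zeta)-\Phi_T(\psi)$ as a telescoping sum over $f$. In the term of $f$, the leaf $f$ is $\zeta$, earlier side branches are evaluated at $\psi+\zeta$, and later ones at $\psi$.

Let $b^*(T')$ be defined like $b(T')$, but for $\Phi_{T'}(\psi+\zeta)$ acting modulo terms of degree greater than $h$ in $\zeta$. Then $b^*(T')\le2^{N_{T'}/2}b(T')$. The product $\mathcal H\otimes\bigwedge^{p-1}\mathcal H\to\bigwedge^p\mathcal H$ has norm $\sqrt p$. So Lemma VI.2, (VI.2) and Lemma IV.1.ii give, for $N\le h$,
$$
b(T)\le\mathfrak b(T):=\sum_f\sqrt{N_f}\ K^{|f|}\prod_{T'\text{ earlier}}b^*(T')\prod_{T'\text{ later}}b(T'),\qquad b^*(T)\le2\sqrt h\ \mathfrak b(T).\tag{VI.4}
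$$
Iterating such an inequality produces a sum over decompositions of $T$ into paths. There are at most $K^N$ of these, since each vertex only chooses the child into which its path continues.

*Step 1: a rough bound.* By (VI.4) and induction, $b(T)\le e^{KN^2}$ for $N\le h$. The same argument applies if $T$ contains one vertex of degree two that multiplies by a bounded function, or if some leaves are $\psi+\zeta$. It also gives
$$
\Big\|\int\eta_T(y)\,\varphi(y)\,dy\Big\|\le e^{KN^2}\sqrt{p+1}\ |||\varphi|||_r\tag{VI.5}
$$
with weight $1$, whenever $\varphi$ has degree at most $p$ in $\zeta$.

*Step 2: $N\le\log h$.* If $\log S(T)>\sqrt h$, Step 1 suffices. Otherwise call $T$ good. Its subbranches are then good as well. A good branch has no local vertex, its heights are at most $e^{\sqrt h/\kappa}$, and its scales differ by at most $100\sqrt h$. Let $i$ be its smallest scale, $R=R_i$, and $r$ its largest radius.

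The terms of $\eta_T\Xi$ with exactly one $\zeta$ have norm $\lesssim\sum_f\Pi_f$. We claim that the other terms have total norm at most one. In proving this we ignore factors $e^{K\sqrt h}$, which include those of Step 1.

Sort these terms by the vertex at which the paths from the root to the $\zeta$'s first separate, and fix the integration variable of the packet there. At least two of the three branches beyond that vertex contain a $\zeta$. So we obtain $O(N)$ terms of the form
$$
\pm\int\eta_1(y)\,\eta_2(y)\,\varphi(y)\,dy,\qquad \varphi(y)=\Phi_3(y)\,\Theta(y)\,\Xi .
$$
Here $\Theta$ is the path from the root, and $\Phi_3$ is evaluated at $\psi$ or at $\psi+\zeta$. By (VI.2), $\|\varphi\|_2\le R^{-1}$. Moreover, $\int e^{iq\cdot y}\Phi_3(y)\Theta(y)\,dy$ is itself a branch, with one vertex of degree two. So Step 1 gives $\sup_q\|\hat\varphi(q)\|\le1$.

The functions $\eta_1$ and $\eta_2$ have momenta in $\Omega_i$, up to sign. Let $\phi_1,\phi_2$ be Gevrey cutoffs to these sets, and put
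$$
\mathcal G(y_1,y_2)=\int\check\phi_1(y_1-y)\,\check\phi_2(y_2-y)\,\varphi(y)\,dy .
$$
Our term equals $\int\eta_1(y_1)\eta_2(y_2)\,\mathcal G(y_1,y_2)$. By Plancherel and Lemma II.2.i,
$$
\|\mathcal G\|_2^2\lesssim R^{-2}\int_{|q_0|\lesssim1/R}\theta_i(\mathbf q)\,\|\hat\varphi(q)\|^2dq\ \lesssim\ R^{-2}\big(R^{-1/4}R^{-2}+R^{-5/2}\big).
$$
We used the $L^2$ bound for $|\mathbf q|\ge R^{-1/2}$ and the supremum bound for $|\mathbf q|<R^{-1/2}$.

By (VI.5), applied twice, the term is at most $R^2\sum\|1_{\square_1\times\square_2}\mathcal G\|_2$. Cubes at distance greater than $h^3r$ from the root contribute negligibly, because (VI.2) holds for a good branch with the weight $w_{M^{1/8}r}$. The term is therefore at most $e^{K\sqrt h}R^{-1/8}$. Since $R\ge M^{h/Q^2}$, the claim follows.

Thus $b(T)\le K\sum_f\Pi_f+1$ for good $T$. Iterating this for $\max(b,1)$ gives $b(T)\le K^N$.

*Step 3: $N\le h$.* Call a branch big if it has more than $\log h$ leaves. Order the children of each vertex so that the last child is big whenever some child is. Then at most $N/\log h$ big branches are not last children.

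Iterate (VI.4) until only branches that are not big remain, and bound these by Step 2. Their factors $2^{N_{T'}/2}$ multiply to at most $2^{N/2}$. A factor $2\sqrt h$ arises only at a big branch that is not a last child. Consider a factor $\sqrt{N_f}$.

- If some earlier side branch of its path is big, bound the factor by $\sqrt h$ and charge it to that branch.
- Otherwise bound it by $2^{N_f}$. The $N_f$ leaves involved are not involved in any other path.

All these factors together are at most $K^N(2h)^{N/\log h}\le K'^N$.

*Step 4: $N>h$.* Use (VI.3), following at each vertex a child with the largest number of leaves. Each side branch then has at most $N/2$ leaves. Repeat on the side branches that have more than $h$ leaves. By induction on $N$, (VI.3) is used at most $2N/h-1$ times. The cost is $(Kr_h)^{2N/h}\le K'^N$. ∎

**Corollary VI.4.** *Consider a cluster of level $h$ with $m\ge2$ external legs. Suppose that its vertices are quartic or local, and that its internal scales are at least $h/Q^2$. Then its value has weighted $L^1$ norm at most*
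$$
R_h^{30m}\,K^N\prod_{v\ \rm quartic}M^{\mathfrak a_v/100}\prod_{v\ \rm local}M^{h/Q^2}\ \mathrm{wt}.
$$

**Proof:** Consider the subtree spanned by the external legs. Call a vertex special if it carries an external leg or if this subtree branches there. There are at most $2m$ special vertices, and they are joined by at most $2m$ paths. Everything else consists of branches.

By (H4), a special quartic vertex, with unit frequency cutoffs on its legs, has weighted $L^1$ norm $\lesssim\varepsilon R_h^{13}$. Estimate each path by (VI.2) and Lemma IV.1.iv, at the cost of a factor $r_h$, applying the paths successively to the vector $\Xi_0$ of (VI.1). Estimate the branches by Proposition VI.3. The sum over packets, with the factors $H_v^\kappa$, is controlled by (H3). ∎

**Proof of Theorem VI.1:** Let $I_t=[Q^t,Q^{t+1})$. Since $\sum_{h\in I_t}1/h\ge3300$, there is an $h_t\in I_t$ with
$$
33\,h_t\,m(h_t)\le\tfrac1{100}\sum_{h\in I_t}m(h).\tag{VI.6}
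$$
Take these levels for all $t\ge t_0$ with $Q^{t+1}\le j$, where $t_0$ is a large constant, and append the level $j$. The first level is bounded by a constant. Its clusters are therefore bounded by $K^N\mathrm{wt}$, by taking weighted $L^1$ norms of all lines and vertices.

At each later level, apply Corollary VI.4, with the clusters of the preceding level as local vertices. Consecutive levels have ratio at most $Q^2$. Each leg that leaves a cluster of level $h_t$ costs $R_{h_t}^{30}$ at that level and at most $KR_{h_t}\le R_{h_t}^2$ at the next. By (VI.6), the product of all these costs is at most $M^{\mathfrak a/100}\prod_tR_{h_t}^{-m(h_t)}$.

This proves the first claim. For the second, stop at the first level $h_t\ge\sqrt j$. ∎

**Remark VI.5.** We can now justify (V.1). Only finitely many modes have momentum in $\Omega_1$. Adjoin to them the modes of any one further momentum, and multiply $W^{(j)}$ by $z$. By Proposition V.4 and Theorem VI.1, the nonconstant part of (V.1) converges for $|z|\le1$. For small $z$, the integral $\int e^{zV_j}d\mu_{C_j}$ equals its constant term times the exponential of the nonconstant part of ${:}\tilde W{:}$. By analytic continuation this remains true at $z=1$. The constant term is nonzero there, because Gaussian convolution is injective.

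## VII. Overlapping Loops

In §VII and §VIII, $j$ is large. We write $R=R_j$, $\theta=\theta_j$ and $[\,\cdot\,]=[\,\cdot\,]_{r_j'}$, and
$$
x\preceq y\quad\text{means}\quad x\lesssim\varepsilon^{3/2}R^{20\delta}y .
$$

Let $m\in\{2,4\}$. By Proposition V.4 and Theorem VI.1, the diagrams with $N>j^2$ contribute $\lesssim\varepsilon^2R^{-10}$ to $[\tilde W_m]$. In each remaining diagram, evaluate the clusters of the level $h$ given by Theorem VI.1, and expand the other determinants. This gives a sum of *graphs*.

The momentum of a tree line is a signed sum of external momenta and of the loops that flow through it. We call this sum the *form* of the line. Give a loop of scale $i$ the measure $R_i|U|\,d^*p$, whose spatial part is regular by Lemma III.3.ii. Let $\mathcal P$ be the measure of the event that each tree line has its momentum in the neighbourhood of its scale. A loop $\Delta_i$ improves any of the following bounds on $\mathcal P$ by the factor
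$$
\varepsilon^{1/2}\,i\,R_i^{-1+\delta}.\tag{VII.1}
$$
Estimating the tree lines and vertices pointwise, we see that a graph $\mathfrak G$ obeys
$$
[\mathfrak G]\le c_{\mathfrak G}\,R^{m/2-2}\,2^{j\#_j}\,M^{-\mathfrak a/16}\,\mathcal P,\qquad c_{\mathfrak G}=K^NM^{\mathfrak a/12}R_h^{-m(h)}R^{2-m/2}\,\mathrm{wt}.\tag{VII.2}
$$
As before, sums over graphs include the coefficients of their diagrams. Apart from $W_4^{(j)}$ itself, a graph consisting of one quartic vertex has $m=2$, a $\Delta_j$ loop, and $c_{\mathfrak G}\lesssim\varepsilon$. The next lemma counts all other graphs.

**Lemma VII.1.** *One can attach an integer $d\ge0$ to each graph so that $\mathcal P\le K^NM^{-d\sqrt j/2}$, and so that the graphs with a given $d$ obey $\sum K^Nc_{\mathfrak G}\lesssim\varepsilon^2j^{12d}$. Consequently, after discarding an error $\lesssim\varepsilon^2R^{-10}$, we have $\sum K^Nc_{\mathfrak G}\lesssim2^j\varepsilon^2$.*

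**Proof:** Root the tree, and process its lines from the leaves towards the root. Initially every loop is *fresh*. If at least two fresh loops flow through the current line, *mark* the line and declare all these loops no longer fresh. Let $d$ be the number of marked lines.

Each marked line carries two loops that flow through no line marked earlier. Integrate these pairs in the reverse order of marking. By Lemma II.2.iii, each pair gives a factor $R_h^{-1/2}\le M^{-\sqrt j/2}$.

A processed line carries at most one fresh loop. So a marking removes no more loops than the number of other legs of the vertex just beyond the marked line. In total at most $3d+m(h)$ loops are removed, and there are at most $N^{6d+2m(h)}$ ways to choose them. The other loops run along edge disjoint paths. They are determined by a partial pairing of the legs at each vertex, for which there are at most $K^NN^{m(h)}$ choices.

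Now use $N\le j^2$, $N^3\le R_h$ and Proposition V.4. For the last statement, discard the graphs with $d\ge100\sqrt j$. ∎

Let $\mathrm{Lad}$ be the sum of the ladder graphs with rungs $W_4^{(j)}$. Let $\mathrm{Sun}$ be the sum of the *sunset* graphs, in which two vertices $W_4^{(j)}$ each carry one external leg and are joined by three lines.

**Proposition VII.2.**

i) *$\tilde W_4=W_4^{(j)}+\mathrm{Lad}+Y$, where $[Y]\preceq R^{-1}$ at all momenta and, for $j<J$, $\|Y\|_{j+1}\lesssim\varepsilon^{3/2}R^{-\kappa}$.*

ii) *$[\sigma_j]\lesssim\varepsilon^{3/2}\,2^{j\#_j}R^{-2+\delta}$.*

iii) *$|\nabla(\sigma_j-\mathrm{Sun})|\preceq R^{-1-1/160}$ on $\Omega_j$.*

**Proof:** *Step 1: one factor $R^{-1}$.* Consider a graph, other than $W_4^{(j)}$, that has no $\Delta_j$ loop. Suppose that no tree line of scale $j$ carries two loops. Each factor in (V.1) has at least four legs, and each loop of scale $j$ joins two different factors. So an end of the tree $T$ has at most one loop leg and at least two external legs. Hence $m=4$ and $T$ is a path with quartic ends. Each inner factor has exactly two loop legs, one running in each direction. The graph is therefore a ladder.

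So every graph other than $W_4^{(j)}$ and the ladders has a $\Delta_j$ loop, or a tree line of scale $j$ that carries two loops. By (VII.1) and Lemma II.2.iii, respectively,
$$
\mathcal P\le K^N\varepsilon^{1/2}jR^{-1+\delta}\qquad\text{or}\qquad\mathcal P\le K^Nj^3R^{-1}.\tag{VII.3}
$$
This proves the bound on $[Y]$.

*Step 2: part* ii). The graphs without a $\Delta_j$ loop contribute $\lesssim\varepsilon^22^jj^3\,2^{j\#_j}R^{-2}$. For graphs with a $\Delta_j$ loop and $d\ge1$, use (VII.1) and Lemma VII.1. The factor $j$ is absorbed by $\sum_{d\ge1}(j^{12}M^{-\sqrt j/2})^d$. For $d=0$, integrate one $\Delta_j$ loop by Lemma III.3.v. This gives a factor $\varepsilon R^{-1+\delta}$ in place of (VII.1).

*Step 3: a second gain.* If $\mathfrak a\ge j/10$, then (VII.2) contains the extra factor $R^{-1/160}$. Otherwise all vertices are quartic and all scales exceed $0.9j$. We may then apply Lemma II.2 to every line with $\epsilon\approx R^{-0.9}$. For $m=4$, assume for now that all three external transfers have $|\mathbf q|\ge R^{-0.1}$.

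Call a form *trivial* if it reduces to a single loop momentum or a single external momentum. Every form has an odd number of terms. So a nontrivial form contains two loops, or else consists of one loop and an external transfer. In either case its constraint has measure $\lesssim R^{-0.4}$.

We claim that $\mathcal P\le K^NR^{-1.1+4\delta}$ in each of the following cases.

a) *There are two $\Delta$ loops, or one $\Delta$ loop and a nontrivial form.* Use (VII.1).

b) *There are a form $P$ with at least two loops and a nontrivial form $P'$ with a different set of loops.* One of the two forms has at least two loops, including one that the other lacks. Integrate that loop by (II.1). Then apply Cauchy–Schwarz and Lemma II.2.ii. The result is $\lesssim\epsilon|\log\epsilon|^3R^{-0.2}$.

c) *Two forms $P'\neq\pm P$ contain the same loops, at least two.* Removing their two lines cuts the tree into three parts, and these loops run from one outer part to the other. So $P\mp P'$ is the sum of the external momenta on the middle part, and their number is even. It is therefore a transfer, and $m=4$. By Lemma II.2.i, we may apply Lemma II.2.iii with $t\lesssim R^{-0.4}$.

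Without the assumption on the transfers we still have (VII.3). So for $m=4$ the graphs treated so far have a sum that obeys
$$
[\,\cdot\,]\preceq R^{-1}\Big(R^{-1/160}+\sum_{\text{transfers}}1\{|\mathbf q|\le R^{-0.1}\}\Big).
$$
Lemma IV.5.ii and (IV.2) give the bound required in i). For $m=2$, they obey the bound in iii), since a derivative costs $O(R)$.

*Step 4: the remaining graphs.* Either there is exactly one $\Delta$ loop and all forms are trivial, or there is no $\Delta$ loop and every nontrivial form equals $\pm P$, where $P$ has at least two loops. We show that some vertex carries three external legs if $m=4$. If $m=2$, we show that some vertex carries both external legs, unless the graph is a sunset.

Suppose that no vertex is of this kind. Then the tree has at least two ends. At an end that has no loop to itself, the tree line has a nontrivial form, which contains all loops at that end. In the first case at most one end has such a self-loop, and we have a contradiction.

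In the second case all ends have the form $\pm P$. Since a loop has only two endpoints, the tree is a path and all of its lines have the form $\pm P$. The two other legs of an inner vertex must then be external, with momenta that cancel identically. This has been excluded. So there are only two vertices. As $P$ has two loops, the graph is a sunset.

For $m=4$, each remaining graph thus has the value $W_4^{(i)}\,f(k_a)$, where $f$ includes the factor (VII.3). Lemma IV.4.ii and (H3) complete the proof of i).

For $m=2$, the external momentum enters only the vertex that carries both external legs. Its transfers are $q=0$ and $q'=\pm(k-p)$, where $p$ contains a loop momentum. By (H5), its $k$ derivative is $\lesssim\varepsilon R^{7/8}$ unless $|\mathbf k-\mathbf p|\le R^{-3/4}$. That exceptional event has measure $\lesssim R^{-3/2}$. With (VII.3), the gradient is $\preceq R^{7/8}R^{-2}+R^{-3/2}$. This proves iii). ∎

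## VIII. Ladders and the Sunset Graph

Put $\alpha=R^{-1/100}$, and let $\{\chi_c\}$ be a Gevrey partition of unity subordinate to cubes $c$ of side $2\alpha$. On $\Omega_j$ the gradient $\nabla a_j$ is uniformly Lipschitz. Call two cubes *transversal* if the lines spanned by $\nabla a_j$ at their points in $\Omega_j$ always make an angle of at least $\alpha$. Since the curvature is positive, a cube that meets $\Omega_j$ fails to be transversal to only $O(1)$ others. These lie within $O(\alpha)$ of it or of its antipode.

**Lemma VIII.1.** *Let $c,c'$ be transversal, $U\in\{C_j,D'_{j+1}\}$ and $p'=q\pm p$. For any smooth $\phi(p,q)$,*
$$
\Big|\nabla_{\mathbf q}\!\int\!\phi\,\chi_c(\mathbf p)\chi_{c'}(\mathbf p')\,U(p)\,C_j(p')\,d^*p\Big|\lesssim\alpha^{-2}R^{2\delta}\!\int\big(|\phi|+|\nabla\phi|\big)\frac{R\,d^*p}{|A_j(p)|},
$$
*where the last integral is restricted to $p,p'\in\Omega_j$, $\mathbf p\in c$, $\mathbf p'\in c'$.*

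**Proof:** Given a unit direction $\mathbf n$, let $\mathbf u(\mathbf p)$ be the shortest vector with
$$
\mathbf u\perp\nabla a_j(\mathbf p),\qquad \mathbf n\pm\mathbf u\perp\nabla a_j(\mathbf p').
$$
Then $|\mathbf u|\lesssim\alpha^{-1}$ and $|\nabla\mathbf u|\lesssim\alpha^{-2}$. To the derivative of the integrand in the direction $\mathbf n$, add the divergence in $\mathbf p$ of $\mathbf u$ times the integrand. This does not change the integral. Both lines are now differentiated tangentially, and Lemma III.3.iv applies. ∎

**Proposition VIII.2.** *$|\nabla_{\mathbf k}\mathrm{Sun}|\preceq R^{-1-1/100}$ on $\Omega_j$.*

**Proof:** Insert the partition of unity on all three lines. If the cube of the tree line is transversal to the cube of one of the loops, apply Lemma VIII.1 to that loop. By (H5), the gradient of a vertex is $\lesssim\varepsilon R^{7/8}$ outside an event of measure $\lesssim R^{-3/2}$. By Lemma II.2.iii, these terms add up to $\preceq\alpha^{-2}(R^{7/8}R^{-2}+R^{-3/2})$.

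In the other terms, the normals at all three momenta are parallel up to $O(\alpha)$. Let $\mathbf p(\mathbf n)$ be the point of $F_j$ with outer normal $\mathbf n$. Conservation of momentum has the form $k+p_1=p_2+p_3$. If $\mathbf p_1$ is near $\mathbf p(\mathbf n)$, it forces $\mathbf k$ to lie within $O(\alpha)$ of one of
$$
\mathbf p(\mathbf n),\qquad \mathbf p(-\mathbf n),\qquad 2\mathbf p(-\mathbf n)-\mathbf p(\mathbf n)\pmod{2\pi\mathbb Z^3}.
$$
Up to the sign of $\mathbf n$, each of these maps parametrizes a uniformly convex surface by its normal. In the last case, that surface bounds a Minkowski sum. So each map has a Lipschitz inverse, and $\mathbf p_1$ is confined to $O(1)$ balls of radius $O(\alpha)$. By Lemma II.2.iii, these terms contribute $\preceq\alpha R^{-1}$ to the gradient. ∎

By (II.1) and Lemma II.2.i, with $\epsilon\approx1/R$, the ladders with $n$ rungs and transfer $q$ obey
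$$
[\,\cdot\,]\le(K\varepsilon)^n\,R^{-1}g(\mathbf q)\,\theta(\mathbf q)^{n-2}\qquad\text{on }\Omega_j^4.\tag{VIII.1}
$$
Here $R^{-1}g\lesssim\theta$ for particle–hole ladders, and $R^{-1}g\lesssim R^{-1/2}$ for particle–particle ladders. By (IV.2), this bound just fails to make the norm small.

**Proposition VIII.3.** *For $j<J$, $\|\mathrm{Lad}^0\|_{j+1}\lesssim\varepsilon^{3/2}R^{-\kappa}$.*

**Proof:** Insert $\chi_c\chi_{c'}$ on the two lines of the first bubble. Call a pair that is not transversal *forward* if the ladder is of particle–hole type and $c,c'$ are within $O(\alpha)$ of each other. Call the other pairs that are not transversal *parallel*.

For a particle–hole ladder, transversal pairs force $|\mathbf q|\gtrsim\alpha$ and parallel pairs force $|\mathbf q|\gtrsim1$. So if the pair is not forward and $n\ge3$, the second bubble gives a factor $R^{-0.49}$, and Lemma IV.5.ii applies. Three cases remain.

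*Parallel pairs, $n=2$.* Represent the rungs by packets, and put $H_0=R^{1/10000}$. The packets of height greater than $H_0$ have a sum with $[\,\cdot\,]\lesssim\varepsilon H_0^{-\kappa'}=\varepsilon R^{-10\kappa}$. By (VIII.1), (IV.2) and Lemma IV.5.ii, the terms that contain them have norm $\preceq R^{-9\kappa}$.

A packet of height at most $H_0$ is also a packet of height one, with size larger by a factor of at most $H_0^4$. By (IV.1), the rest of the term $(c,c')$ is a packet of height one and size $\lesssim\varepsilon^2H_0^8\alpha^2$. It vanishes unless $\mathbf q$ lies in a certain ball of radius $O(\alpha)$.

Decompose this packet into cells with $H=1/\alpha$. If one external cube is fixed, its partner on the same rung has $O(1)$ possibilities. By Lemma II.2.i, the other pair has $O(\alpha^{-3/2})$ possibilities. By Lemma IV.5.i, the sum over all $O(\alpha^{-2})$ parallel pairs is a packet of height $1/\alpha$ and size
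$$
\lesssim\varepsilon^2H_0^8\,\alpha^{1/2}\le\varepsilon^2R^{-1/250}.
$$
By (VIII.1), it also obeys $[\,\cdot\,]\lesssim\varepsilon^2R^{-1/2}$.

*Transversal pairs, $n=2$.* Let $\mathcal T$ be the sum of these terms. For each pair, the constraint on the loop has measure $\lesssim R^{-1}$, and $O(\alpha^{-2})$ pairs contribute at a given $\mathbf q$. So $[\mathcal T]\lesssim\varepsilon^2\alpha^{-2}R^{-1}$. By Lemma VIII.1 and (H5), as in the preceding proof,
$$
|\nabla\mathcal T|\lesssim\varepsilon^2R^{2\delta}\alpha^{-2}\big(R^{7/8}\alpha^{-2}R^{-1}+R^{-1/2}\big)\lesssim\varepsilon^2R^{-1/12}\qquad\text{on }\Omega_j^4.
$$
Take cells with $H=R^{23/24}$, choose a point $\mathbf k_{\mathbf s}$ of $\Omega'^4$ in each, and put
$$
\mathcal T'=\sum_{\mathbf s}\mathcal T(\mathbf k_{\mathbf s})\prod_a\chi_{s_a}.
$$
By Lemma IV.5.i and (IV.2), $\|\mathcal T'\|_{j+1}\preceq R^{\kappa-1/24+1/50}$.

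Since $H^{-2}\ll R^{-1}$, the segment between two points of $\Omega'^4$ in the same cell stays in $\Omega_j^4$. So $|\mathcal T-\mathcal T'|\lesssim\varepsilon^2R^{-25/24}$ on $\Omega'^4$. Lemma IV.5.ii now gives $\|\mathcal T-\mathcal T'\|_{j+1}\preceq R^{\kappa-1/100}$.

*Forward pairs, all $n$.* Fix the momenta of the other bubbles. In the first bubble, either line may be the tree line. The other line is then $D'_{j+1}$, with coefficient one, or $C_j$, with coefficient $\int_0^1s\,ds=\frac12$. Since $q_0=0$, these possibilities add up to
$$
\int\phi(p)\,\big(D_j(p)D_j(p+q)-D'_{j+1}(p)D'_{j+1}(p+q)\big)\,d^*p .
$$
Here $\phi$ is the product of $\chi_c\chi_{c'}$ and the two adjacent rungs.

On $c$, use the coordinates $(\xi,\mathbf y)$, where $\xi=\xi_j(\mathbf p)$ and $\mathbf y$ consists of two suitable Cartesian coordinates. Summed over the pairs, the values of $\mathbf y$ that contribute have measure $\lesssim R^{-1}g(\mathbf q)$. For each of them, the sum over $p_0$ and the integral over $\xi$ converge absolutely, with the bound $O(\varepsilon^2)$.

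Varying $p$ leaves $q$ fixed. So, by (H5), $|\nabla\phi|\lesssim\varepsilon^2R^{7/8}$, except for a set of $\mathbf y$ of measure $\lesssim R^{-3/2}$. Off this set we make three replacements.

1. Replace the covariances by their models from Lemma III.3.iii. The relative error is $O(R^{-1+2\delta})$.
2. Replace $\phi$, the factors $Z_j$ and the Jacobian by their values at one point of the fibre. The relative error is $O(R^{-1/8})$.
3. Replace $\xi'=\xi_j(\mathbf p+\mathbf q)$ by $\xi+s$, with $s=s(\mathbf y)$. Since $|\mathbf q|\lesssim\alpha$, we have $d\xi'/d\xi=1+O(\alpha R^{2\delta})$ on the fibre, and the relative error is $O(\alpha R^{2\delta})$.

To see the first and third errors, write the bubble as $C_j\otimes D_j+D'_{j+1}\otimes C_j$, and likewise for the model. In each term, integrate over the argument of the singular factor. The displacement then falls on $\bar D_j-\bar D_{j+1}$, whose gradient is $O(R^2)$.

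After these replacements, the integral over each fibre is zero by (III.1). So the forward terms have a sum that obeys
$$
|\cdot|\preceq\alpha R^{-1}g(\mathbf q)+R^{-3/2},\qquad[\,\cdot\,]\preceq R^{-1}g(\mathbf q).
$$
By Lemma IV.5.ii and (IV.2), its norm is $\preceq R^{\kappa'}\alpha^{1/2}=R^{-1/250}$. ∎

## IX. The Fermi Surface

**Proof of Theorem V.2:** If $j$ is bounded by a constant, Proposition V.4, Theorem VI.1 and Lemma III.3.ii show that $[\sigma_j]$ and $[\tilde W_4-W_4^{(j)}]$ are $\lesssim\varepsilon^{3/2}$. All estimates of §VII and §VIII then hold with $\mathrm{Lad}=\mathrm{Sun}=0$. So we may use those estimates for every $j$. We take $\varepsilon$ so small that $K\varepsilon^{1/2}\le\frac12$ for the constants $K$ that occur below.

*(H1)* is Proposition VII.2.ii. For $j=J$ nothing more is claimed, so let $j<J$.

*(H2).* By Propositions VII.2.iii and VIII.2, $|\nabla_{\mathbf k}\sigma_j|\preceq R^{-1-1/160}$ on $\Omega_j$. Also $|\nabla^3\sigma_j|\preceq R$. Interpolation on segments of length $R^{-1-1/320}$ gives $|\nabla^2_{\mathbf k}\sigma_j|\preceq R^{-1/320}$ on $\Omega_{j+1}$.

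*(H3).* Indicating the step by a subscript, we have
$$
W_4^{(j+1)}=W_4^{(1)}+\sum_{i=1}^j\Big(Y_i+\mathrm{Lad}_i^0+(\mathrm{Lad}_i-\mathrm{Lad}_i^0)\Big).
$$
By Lemma IV.4.iii, $\|\mathrm{Lad}_i\|_{i+1}\lesssim\varepsilon^2$. Hence Lemma IV.4.i and Propositions VII.2.i and VIII.3 give
$$
\|W_4^{(j+1)}\|_{j+1}\le\frac\varepsilon2+K\varepsilon^{3/2}\sum_{i=1}^j\Big(R_i^{-\kappa}+\frac{R_i}{R_j}\Big)\le\varepsilon .
$$

*(H4).* If $\#_{j+1}=0$, this follows from (H3). Otherwise, (VII.2) shows that the increment is $\lesssim\varepsilon^{3/2}2^{j\#_j}$, while the allowed bound has at least doubled.

*(H5).* We have $R_{j+1}\theta_{j+1}\ge M^{1/2}R_j\theta_j$ and $\theta_j\gtrsim R^{-1/2}$. So it suffices to prove (H5), at scale $j$ and with $K\varepsilon^{3/2}$ in place of $\varepsilon$, for $Y+\mathrm{Lad}$. This follows from Proposition VII.2.i and (VIII.1), except for the derivative of a particle–hole ladder in a direction that fixes its own transfer. Such a derivative acts only on the end rungs. By (H5), it produces a factor $R\,\theta(\mathbf p-\mathbf y)$, where $\mathbf p$ is a loop momentum and $\mathbf y$ is fixed. The integral of this factor against a regular measure is $\lesssim R^{1/2}$. ∎

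**Lemma IX.1.** *For each fixed $j$, the kernels $\sigma_j$ and $W_4^{(j+1)}$ converge, locally uniformly with all derivatives, as $L\to\infty$ and then $\beta\to\infty$.*

**Proof:** The derivatives are uniformly bounded, so pointwise convergence suffices. At the first scale, each term of the tree expansion converges by dominated convergence, and the series converges uniformly.

For $j\ge1$ use induction. The covariances converge for $k_0\ne0$, by Definition III.2 and Lemma III.1. By Proposition V.4 and Theorem VI.1, the diagrams with many legs have a uniformly small sum. The others give finitely many Riemann sums. Their only singular factors are the loops $D'_{i+1}$ and $\Delta_i$, to which the region $|k_0|\le t$ contributes $O(t|\log t|)$ uniformly. ∎

**Proof of Theorem I.2:** Let $T_j$ be the quadratic kernel of $\log\int e^{V_j(\psi+\zeta)}d\mu_{D_j}(\zeta)$. The Dyson expansion and Wick's rule give the usual identity $G_{\beta,L}=D_0+D_0^2T_0$. Integrating out $C_j$ and then completing the square, as in [FKTo, Lemma C.2], gives
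$$
T_j=\frac{\sigma_j}{1-\sigma_jD'_{j+1}}+\frac{T_{j+1}}{(1-\sigma_jD'_{j+1})^2},\qquad T_J=\sigma_J.\tag{IX.1}
$$
If $C_j(k)=0$, then (IX.1) says that $D_j+D_j^2T_j=D_{j+1}+D_{j+1}^2T_{j+1}$ at $k$.

Given $k$, let $h\le J$ be the largest index with $k\in\Omega_h^\circ$. Then $C_j(k)=0$ for $j<h$, $D_h(k)=1/A_h(k)$, and $|A_h(k)|\gtrsim R_h^{-1}$. For $j\ge h$ we have $|D'_{j+1}(k)|\lesssim R_j$. So (IX.1) and (H1) give $|T_h(k)|\lesssim\varepsilon R_h^{-2+2\delta}$, and
$$
\frac1{G_{\beta,L}(k)}=\frac{A_h(k)}{1+T_h(k)/A_h(k)}=A_h(k)+O\big(\varepsilon R_h^{-2+2\delta}\big).\tag{IX.2}
$$
By (IX.1), (H1) and Lemma IX.1, $G_{\beta,L}$ converges, locally uniformly on $k_0\ne0$, to a continuous function $G$.

From now on, $\sigma_j$ denotes the limit. Put $A=A_0-\sum_j\sigma_j$, $a=-A(0,\cdot)$ and $Z=-i\partial_{k_0}A(0,\cdot)$. By (H1), the $C^{1,1/2}$ norm of $A-A_0$ is $\lesssim\varepsilon$, and $|A-A_h|\lesssim\varepsilon R_h^{-2+2\delta}$. Since $R_h^{-1}\lesssim|k_0|+|a|$, part ii) follows from (IX.2).

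By (H1), $F_{j+1}$ lies within $O(\varepsilon R_j^{-2+2\delta})$ of $F_j$, and $|\nabla^3a_j|\lesssim R_j^{1+2\delta}$. Together with (H2), this shows that $F_j$ and $F_{j+1}$, written as graphs over $F$, differ by $O(\varepsilon R_j^{-1/500})$ in $C^2$. Their limit is $F_\lambda$. This proves i).

If $a(\mathbf k)\ne0$, the index $h$ stays bounded, so $G_{\beta,L}(k_0,\mathbf k)$ is bounded uniformly. Also $G_{\beta,L}-1/A_0=O(k_0^{-2})$ for large $k_0$. So (I.1) converges to $\frac12+\int\frac{dk_0}{2\pi}\operatorname{Re}G$, and
$$
n(\mathbf k)+\frac{\operatorname{sgn}a(\mathbf k)}{2Z(\mathbf k)}=\frac12+\int\frac{dk_0}{2\pi}\operatorname{Re}\Big(G(k)-\frac1{iZ(\mathbf k)k_0-a(\mathbf k)}\Big).
$$
For $k_0\neq0$ the integrand is continuous in $\mathbf k$ on all of $\mathbb T^3$. By ii) and the bound for large $k_0$, it is $\lesssim\min(|k_0|^{-1/2},k_0^{-2})$. Dominated convergence proves iii). ∎

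## Appendix A: An Example

**Lemma A.1.** *For small $\mu>0$, Hypothesis I.1 holds for*
$$
e(\mathbf k)=\sum_{a=1}^3\Big(2-2\cos k_a+\frac a4\sin^3k_a\Big)-\mu .
$$

**Proof:** Each summand is at least $\frac14(2-2\cos k_a)$, so $F$ lies within $O(\sqrt\mu)$ of the origin. With $\mathbf k=\sqrt\mu\,\mathbf x$ and $f(\mathbf x)=\sum_aa\,x_a^3$, its equation is
$$
|\mathbf x|^2+\tfrac14\sqrt\mu\,f(\mathbf x)+O(\mu)=1 .
$$
This proves part i) of the Hypothesis.

The support function is $1-\frac18\sqrt\mu\,f(\mathbf n)+O(\mu)$, and $f$ is odd. So, to leading order, the curvature radius forms at $\pm\mathbf n$ differ by a nonzero multiple of the restriction to $\mathbf n^\perp$ of
$$
\mathsf D=3\operatorname{diag}(a\,n_a)-f(\mathbf n)\,\mathbb 1 .
$$
Suppose that this restriction vanishes. Then $\mathsf D=\mathbf n\otimes\mathbf u+\mathbf u\otimes\mathbf n$ for some $\mathbf u$, and $n_au_b+n_bu_a=0$ for $a\ne b$.

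If all $n_a\neq0$, then $\mathbf u=0$. Hence $3a\,n_a=f(\mathbf n)$ for all $a$. Multiplying by $n_a^2$ and summing gives $3f=f$. So $f=0$ and $\mathbf n=0$, which is impossible.

If one component of $\mathbf n$ vanishes, the corresponding diagonal entry gives $f(\mathbf n)=0$. The other two components $n_a,n_b$ are then nonzero, and $u_a=3a/2$, $u_b=3b/2$. So $(n_a,n_b)$ is proportional to $(a,-b)$, and $f(\mathbf n)$ is a nonzero multiple of $a^4-b^4$. This is again a contradiction. Part ii) follows by compactness. ∎

## Notation

| Symbol | Description | Reference |
|---|---|---|
| $R_j,\ \rho_j,\ r_j,\ r_j'$ | length scale and Gevrey radii | Conventions II.1 |
| $\langle U\rangle$ | mass of a covariance per unit area | Conventions II.1 |
| $[f]_r,\ w_r$ | Gevrey majorant and weight | Conventions II.1 |
| $g$ | intersection density of two shells | before (II.1) |
| $\Omega_j,\ \Omega_j^\circ$ | neighbourhood of $F_j$ and its core | Definition III.2 |
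| $C_j,\ D_j,\ D_j',\ \Delta_j$ | covariances | Definition III.2 |
| $\#_j$ | number of legs outside $\Omega_j$ | before (H1) |
| $\mathsf s(\Gamma),\ \Vert\Gamma\Vert_j$ | size of a packet, norm of a quartic kernel | Definition IV.2 |
| $\mathcal M$ | sum over cells | before (IV.2) |
| $\theta_j$ | decay in a particle–hole transfer | before (H3) |
| $N,\ \mathfrak a,\ \mathrm{wt}$ | legs, age and weight of a diagram | Definition V.3 |
| $\Phi_T,\ b(T)$ | value and normalized norm of a branch | before Proposition VI.3 |
| $\preceq,\ \mathcal P$ | bound up to $\varepsilon^{3/2}R^{20\delta}$; measure of the constraints | beginning of §VII |
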